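\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}

\title[Rigid Phases of Multimatrix Models]{Rigid Phases of Hermitian Multimatrix Models: The Schwinger--Dyson Equation and Property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
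For every $n\geq2$ we construct a confining polynomial potential in $n$ noncommuting variables whose Schwinger--Dyson equation has a continuum of solutions generating pairwise non-isomorphic $\mathrm{II}_1$ factors. None of these factors embeds in a free group factor. This disproves Voiculescu's conjecture on the von Neumann algebras of free Gibbs laws, when these laws are defined by the Schwinger--Dyson equation. Our solutions are large $N$ limits of metastable phases of the matrix model. They have finite free entropy, and they locally maximize entropy minus energy along polynomial changes of variables; we do not show that they are global maximizers. We also find polynomial potentials for which the equation has solutions that cannot be approximated by matrices at all.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Noncommutative integration by parts}

\subsubsection{}
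Let $L=\C\langle x_1,\dots,x_n\rangle$ be the free $*$-algebra on $n$ selfadjoint generators. The free difference quotients and the cyclic derivatives are the linear maps given on a monomial $p$ by
\[
\partial_ip=\sum_{p=p_1x_ip_2}p_1\otimes p_2,\qquad \D_ip=\sum_{p=p_1x_ip_2}p_2p_1.
\]
A \emph{law} is a tracial state $\tau$ on $L$ whose GNS representation is by bounded operators. These operators generate a tracial von Neumann algebra $M_\tau$. Given a selfadjoint potential $V\in L$, we call $\tau$ a \emph{free Gibbs law} for $V$ if it solves the Schwinger--Dyson equation
\begin{equation}\label{eqn:SD}
\tau\otimes\tau(\partial_ip)=\tau((\D_iV)p),\qquad p\in L,\quad 1\leq i\leq n.
\end{equation}

\subsubsection{}
Equation \eqref{eqn:SD} is the large $N$ form of integration by parts against the weight $e^{-N\Tr V(X)}$ on $n$-tuples of $N\times N$ Hermitian matrices. It is also the critical point equation for
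\[
\chi_V(\tau)=\chi(\tau)-\tau(V),
\]
where $\chi$ is Voiculescu's microstates free entropy \cite{V2}. We consider the families
\[
V_\beta=\frac12\sum_{i=1}^nx_i^2+\beta W,
\]
with $W\in L$ fixed and selfadjoint. At $\beta=0$ the only solution is the law of a free semicircular system, and $M_\tau$ is the free group factor $L(\mathbb F_n)$.

\subsection{The isomorphism problem}

\subsubsection{}
Guionnet and Shlyakhtenko \cite{GS} proved that $M_\tau\cong L(\mathbb F_n)$ for all sufficiently small $\beta$. As they explain in \cite[\S1.4]{GS}, this is the perturbative case of a conjecture of Voiculescu \cite[p.~240]{Vsym}, in which $\beta$ is arbitrary. The isomorphism was later extended to classes of convex potentials by Dabrowski, Guionnet and Shlyakhtenko \cite{DGS} and by Jekel \cite{Jekel}. For an arbitrary potential and $n\geq2$, Dabrowski \cite{Dab} showed that $M_\tau$ is a $\mathrm{II}_1$ factor without property $\Gamma$. The recently announced isomorphism of all free group factors \cite{OAI}, see also \cite{Sh}, means that the number of generators cannot supply a counterexample.

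\subsubsection{}
The closest negative result that we know is due to Brown \cite{Brown}. Using property (T) and semicircular perturbations, he found tuples of finite free entropy which do not generate a free group factor. That construction does not produce solutions of \eqref{eqn:SD} with a polynomial potential. There are also non-isomorphism theorems for $q$-deformed semicircular systems \cite{Caspers,DY}, but these concern infinitely many variables.

\subsection{Main result: rigid phases}

\subsubsection{}
For a tuple $p=(p_1,\dots,p_n)$ of selfadjoint polynomials and $s\in\mathbb R$, let $\tau^{sp}$ be the law of $x+sp(x)$ under $\tau$. We say that $\tau$ is \emph{stable} for $V$ if $\chi(\tau)>-\infty$ and, for every such $p$,
\[
\chi_V(\tau^{sp})\leq\chi_V(\tau)\qquad\text{for all sufficiently small }|s|.
\]

Call a function $\varphi$ on a group $\Gamma$ a \emph{limit character} if it is the pointwise limit of normalized characters of irreducible unitary representations whose dimensions are finite and tend to infinity. Let $L_\varphi(\Gamma)$ be the von Neumann algebra generated by its GNS representation. The polynomials $W$ below are \emph{admissible} in the sense of Definition \ref{def:admissible}. In particular, they are sums of Hermitian squares with leading part $\sum_ix_i^D$.

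\begin{thm}\label{thm:main}
Let $\Gamma$ be a finitely presented group with property \textup{(T)}, generated by $n\geq2$ elements of finite order. There are an admissible $W\in L$ and a number $\beta_0$ with the following property. For every $\beta\geq\beta_0$ and every limit character $\varphi$ of $\Gamma$, there is a law $\tau$ such that:
\begin{enumerate}
\item $\tau$ is a free Gibbs law for $V_\beta$;
\item $\tau$ is stable for $V_\beta$;
\item $L_\varphi(\Gamma)$ is a $\mathrm{II}_1$ factor, and it embeds in an amplification of $M_\tau$.
\end{enumerate}
In particular, $M_\tau$ fails the Haagerup property and does not embed in any free group factor.
\end{thm}

The polynomial $W$ is written down from a presentation of $\Gamma$. The law $\tau$ arises from the matrix model with potential $V_\beta$, conditioned to lie near an irreducible representation.

\begin{remark}\label{rem:scope}
For small $\beta$, the solution of \eqref{eqn:SD} considered in \cite{GS} can also be described as the maximizer of $\chi_{V_\beta}$. For large $\beta$ these two notions of free Gibbs law need not agree. Our results refute the conjecture for solutions of \eqref{eqn:SD}, even for stable ones. They do not decide the version in which only global maximizers of $\chi_{V_\beta}$ are allowed.
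\end{remark}

\subsubsection{}
Lemma \ref{lem:change} is a variant of an estimate in the work of Guionnet and Novak \cite{GN} on unitary multimatrix models. Building on \cite{CGM}, they obtain concentration without appealing to convexity \cite[\S6.2]{GN}. A polynomial change of variables preserves total mass, and this forces the defect in the Schwinger--Dyson equation to be small with high probability. They then test the equation on cyclic gradients to bound the observables. We use the fact that the first step needs no smallness of the potential and is local: it works inside any region surrounded by an energy barrier. A moment recursion then gives the norm bounds needed to pass to the limit. Related arguments for entropy maximizers and for confining potentials appear in \cite{JLS} and \cite{GM}.

Property (T) is used twice. It produces the barrier, through a uniform version of the isolation of finite dimensional representations \cite{Wang}. It also lets us recover $L_\varphi(\Gamma)$ from any nearby tuple. This second use is an idea of Popa \cite{Popa}, and rigidity under small perturbations is also behind \cite{Brown}.

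\subsection{A continuum of factors}
In Theorem \ref{thm:main}, neither $W$ nor $\beta_0$ depends on $\varphi$. A single equation can therefore have very many different solutions.

\begin{cor}\label{cor:continuum}
For every $n\geq2$ there is an admissible $W\in L$ such that, for each sufficiently large $\beta$, the potential $V_\beta$ has stable free Gibbs laws $\tau_\theta$, $\theta\in[0,2\pi)$, with the following properties.
\begin{enumerate}
\item Each $M_{\tau_\theta}$ contains a tensor product of two $\mathrm{II}_1$ factors with property \textup{(T)}.
\item For any separable $\mathrm{II}_1$ factor $P$, there are only countably many $\theta$ such that $M_{\tau_\theta}$ embeds in an amplification of $P$.
\end{enumerate}
\end{cor}

Thus the factors $M_{\tau_\theta}$ are not solid, and they fall into continuum many isomorphism classes. Moreover, no law can be transported onto all the free Gibbs laws of this one potential.

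\subsection{Solutions with no matrix model}
The numerical bootstrap for matrix models \cite{Lin,KZ} bounds observables using only \eqref{eqn:SD} and positivity. It is natural to ask whether every law satisfying these constraints at least describes matrices of some kind. It need not, even for two variables.

\begin{thm}\label{thm:phantom}
For every $n\geq2$ there are an admissible $W\in L$ and constants $\eta,C_0>0$ such that:
\begin{enumerate}
\item $N^{-1}\Tr W(X)\geq\eta$ for every $N$ and every $n$-tuple $X$ of $N\times N$ Hermitian matrices;
\item for every $\beta\geq1$, some free Gibbs law $\tau$ for $V_\beta$ satisfies $\tau(W)\leq C_0\beta^{-1/2}$.
\end{enumerate}
For $\beta>C_0^2/\eta^2$, the factor $M_\tau$ in \textup{(2)} is not Connes embeddable.
\end{thm}

This statement relies on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY}. Theorem \ref{thm:main} and Corollary \ref{cor:continuum} do not.

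\subsection{Organization}
Section \ref{sec:Prelims} fixes notation and states the results we quote. Section \ref{sec:Wells} introduces matrix models confined to a well and proves the change of variables inequality. Section \ref{sec:Asymptotics} shows that the limits of such models are stable free Gibbs laws; this is Theorem \ref{thm:abstract}, which involves no group. Section \ref{sec:Kazhdan} builds wells from property (T) and proves Theorem \ref{thm:main}. Corollary \ref{cor:continuum} and Theorem \ref{thm:phantom} are proved in Section \ref{sec:Consequences}.

\section{Preliminaries}\label{sec:Prelims}

\subsection{Laws and matrices}
Let $\Sigma_R$ be the set of laws for which $\|x_i\|\leq R$ for all $i$. Equivalently, it consists of the tracial states with $|\tau(p)|\leq R^{\deg p}$ for every monomial $p$. It is compact and metrizable for pointwise convergence.

We write $\tr=N^{-1}\Tr$. Let $\B_N(R)$ be the set of $n$-tuples of $N\times N$ Hermitian matrices of operator norm at most $R$. Each $X\in\B_N(R)$ has a law $\tau_X\in\Sigma_R$, namely $\tau_X(p)=\tr p(X)$. For a tuple in a tracial von Neumann algebra we put $\|X\|_2^2=\sum_i\|X_i\|_2^2$, using the normalized trace.

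All ultraproducts are tracial ultraproducts along a free ultrafilter. We use the standard fact that unitaries and finite partitions of unity into projections lift from an ultraproduct of matrix algebras.

\subsection{Jacobians and free entropy}
Let $\Vol$ be the Lebesgue measure associated with the quadratic form $\sum_i\Tr X_i^2$. By definition,
\[
\chi(\tau)=\sup_R\inf_{\cO}\limsup_{N\to\infty}\Big(\frac1{N^2}\log\Vol\{X\in\B_N(R):\tau_X\in\cO\}+\frac n2\log N\Big),
\]
where $\cO$ runs over the neighbourhoods of $\tau$. We recall from \cite{V2} that for each $R>0$ there is $c_R>0$ with
\begin{equation}\label{eqn:ball}
\Vol\B_N(R)\geq(c_R/N)^{nN^2/2}.
\end{equation}

For a selfadjoint tuple $p\in L^n$, regard $\partial p=(\partial_jp_i)$ as an $n\times n$ matrix over $L\otimes L^{\mathrm{op}}$, and set
\[
J_{sp}(\tau)=\operatorname{Re}\sum_{l\geq1}\frac{(-1)^{l-1}s^l}{l}\,(\tau\otimes\tau)\Big(\sum_i\big((\partial p)^l\big)_{ii}\Big).
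\]
Suppose $|s|$ is small in terms of $p$ and $R$. Then the series converges uniformly on $\Sigma_R$, so $J_{sp}$ is continuous there. Moreover, $sp$ is a strict contraction on $\B_N(R)$ for the operator norm, for every $N$. Hence $X\mapsto X+sp(X)$ is injective on $\B_N(R)$. Its Jacobian is
\begin{equation}\label{eqn:Jacobian}
\exp\big(N^2J_{sp}(\tau_X)\big),
\end{equation}
because the linear map $H\mapsto AHB$ has trace $\Tr A\Tr B$. For small $|s|$, Voiculescu's change of variables formula \cite[Proposition 3.5]{V2} gives
\begin{equation}\label{eqn:entropychange}
\chi(\tau^{sp})=\chi(\tau)+J_{sp}(\tau).
\end{equation}
Finally,
\begin{equation}\label{eqn:derivatives}
\frac{d}{ds}\Big|_{s=0}J_{sp}(\tau)=\sum_i\tau\otimes\tau(\partial_ip_i),\qquad
\frac{d}{ds}\Big|_{s=0}\tau^{sp}(V)=\sum_i\tau((\D_iV)p_i).
\end{equation}

\subsection{Admissible polynomials}\label{subsec:admissible}
Given an integer $k\geq2$, put $c(t)=\prod_{j=1}^k(t-j)$. Let $\omega(t)$ be the polynomial of degree less than $k$ with $\omega(j)=e^{2\pi\mathrm{i}j/k}$ for $1\leq j\leq k$. Applying $\omega$ is a bijection from selfadjoint operators with spectrum in $\{1,\dots,k\}$ onto unitaries $u$ with $u^k=1$. Its inverse is also given by a polynomial. If $A$ and $B$ are two commuting selfadjoint operators with such spectra, their joint spectral decomposition gives
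\begin{equation}\label{eqn:Lipschitz}
\|(\omega(A)-\omega(B))\xi\|\leq2\|(A-B)\xi\|
\end{equation}
for every vector $\xi$.

\begin{definition}\label{def:admissible}
A polynomial $W\in L$ is \emph{admissible} if
\[
W=\sum_{i=1}^nc(x_i)^{2K}+\sum_jg_j^*g_j
\]
for some $k\geq2$, some $K\geq1$, and finitely many $g_j\in L$ of degree less than $Kk$. A \emph{zero} of $W$ is a selfadjoint tuple $Y$ in a tracial von Neumann algebra for which $W(Y)$ has trace zero.
\end{definition}

Thus $Y$ is a zero exactly when each $Y_i$ has spectrum in $\{1,\dots,k\}$ and $g_j(Y)=0$ for all $j$. Any finite list of relations $g_j$ can be imposed, by taking $K$ large.

Let $D=2Kk\geq4$. We can write
\[
\D_iV_\beta=\beta\,(Dx_i^{D-1}+h_i),\qquad\deg h_i\leq D-2.
\]
Choose an integer $C_1$ which bounds the sum of the absolute values of all coefficients of $h_1,\dots,h_n$, for every $\beta\geq1$. From now on we attach to $W$ the constants
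\begin{equation}\label{eqn:constants}
a_0=\max(C_1,n,k),\qquad R_0=\max(3a_0,28nD^2),\qquad R=R_0+2,
\end{equation}
and abbreviate $\B_N=\B_N(R)$.

\subsection{Property (T) and factors}\label{subsec:T}
If $\Gamma=\langle a_1,\dots,a_n\rangle$ has property (T), there is a \emph{Kazhdan constant} $\kappa>0$ such that
\begin{equation}\label{eqn:Kazhdan}
\max_i\|a_i\xi-\xi\|\geq\kappa\|\xi\|
\end{equation}
for all vectors $\xi$ in every unitary representation without nonzero invariant vectors. The groups $\SL_3(\Z)$ and $\Z^3\rtimes\SL_3(\Z)$ have property (T), and the property is preserved by finite products and finite extensions \cite{BHV}.

We quote two results about von Neumann algebras.
\begin{enumerate}
\item[(A)] A $\mathrm{II}_1$ factor generated by a unitary representation of a property (T) group has property (T). Such a factor does not embed in a $\mathrm{II}_1$ factor with the Haagerup property \cite{CJ,Popa}. The latter property holds for free group factors and passes to amplifications and subfactors.
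\item[(B)] If $n\geq2$ and $\tau$ solves \eqref{eqn:SD}, then $M_\tau$ is a $\mathrm{II}_1$ factor. Indeed, the $\D_iV$ are conjugate variables, so the free Fisher information is finite and \cite{Dab} applies.
\end{enumerate}

\section{Matrix models in a well}\label{sec:Wells}

Throughout this section and the next, $W$ is admissible.

\subsection{Wells and phases}

\begin{definition}\label{def:well}
Let $\rho>0$ and $\eta\in(0,\infty]$. A \emph{well of width $\rho$ and depth $\eta$} is a family of Borel sets $\Omega_N'\subseteq\Omega_N\subseteq\B_N$, indexed by an infinite set of integers $N$, such that:
\begin{enumerate}
\item $\Omega_N'$ contains a zero of $W$;
\item if $X\in\Omega_N'$, $X'\in\B_N$ and $\|X'-X\|_2\leq\rho$, then $X'\in\Omega_N$;
\item $\tr W\geq\eta$ on $\Omega_N\setminus\Omega_N'$.
\end{enumerate}
\end{definition}

The matrix model confined to the well is the probability measure
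\[
\mu_N(dX)=\frac1{Z_N}\mathbf 1_{\Omega_N}(X)\,e^{-N^2\tr V_\beta(X)}\Vol(dX).
\]
We call $\tau\in\Sigma_R$ a \emph{phase} if
\[
\limsup_N\mu_N\{X:\tau_X\in\cO\}>0
\]
for every neighbourhood $\cO$ of $\tau$. Phases exist, since otherwise $\Sigma_R$ would be covered by finitely many sets whose probabilities tend to zero.

\subsection{The energy estimate}

\begin{prop}\label{prop:energy}
There is an integer $C_0\geq1$, depending only on $W$, such that for
\begin{equation}\label{eqn:beta0}
\beta\geq\beta_0:=\max\big(1,\ n/\rho^2,\ 4C_0^2/\eta^2\big)
\end{equation}
we have
\begin{equation}\label{eqn:density}
\mu_N(dX)\leq e^{N^2(C_0\sqrt\beta-\beta\tr W(X))}\,\frac{\Vol(dX)}{\Vol\B_N}\qquad\text{on }\B_N.
\end{equation}
Consequently $\mu_N(\Omega_N\setminus\Omega_N')\leq e^{-N^2}$, and every phase satisfies $\tau(W)\leq C_0\beta^{-1/2}$ and $\chi(\tau)>-\infty$.
\end{prop}

\begin{proof}
Let $Y\in\Omega_N'$ be a zero of $W$. Put $\delta=\beta^{-1/2}$ and $E=Y+\B_N(\delta)$. Since $k+1\leq R$ and $\sqrt n\,\delta\leq\rho$, we have $E\subseteq\Omega_N$.

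Each of the polynomials $c(x_i)^K$ and $g_j$ vanishes at $Y$. A monomial of degree $l$ changes by at most $lR^{l-1}\delta$ in operator norm between $Y$ and a point of $E$. Hence $\tr W=O(\delta^2)$ on $E$. It follows that $\tr V_\beta\leq C_2$ on $E$, for an integer $C_2$ obtained from $n$, $R$ and the coefficients of these polynomials. Therefore
\[
Z_N\geq e^{-C_2N^2}(\delta/R)^{nN^2}\Vol\B_N.
\]
Since $\log(R/\delta)\leq R\sqrt\beta$ and $\tr V_\beta\geq\beta\tr W$, this proves \eqref{eqn:density} with $C_0=C_2+nR$.

Integrating gives
\[
\mu_N\{\tr W\geq t\}\leq e^{-N^2(\beta t-C_0\sqrt\beta)}.
\]
This implies the bound on $\tau(W)$. It also implies the bound on $\mu_N(\Omega_N\setminus\Omega_N')$, because $\beta\eta\geq2C_0\sqrt\beta$. Finally, \eqref{eqn:density} shows that
\[
\Vol\{X\in\B_N:\tau_X\in\cO\}\geq e^{-C_0\sqrt\beta N^2}\mu_N\{\tau_X\in\cO\}\Vol\B_N.
\]
For a phase, \eqref{eqn:ball} now gives a lower bound on the upper limit in the definition of $\chi(\tau)$ which does not depend on $\cO$.
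\end{proof}

\subsection{Change of variables}
Assume from now on that $\beta\geq\beta_0$.

\begin{lem}\label{lem:change}
Let $F_N:\B_N\to\B_N$ be injective $C^1$ maps. Suppose there are continuous functions $J,H,d$ on $\Sigma_R$ such that, for all $N$ and all $X\in\B_N$,
\begin{gather*}
|\det dF_N(X)|=e^{N^2J(\tau_X)},\qquad\|F_N(X)-X\|_2=d(\tau_X),\\
\tr V_\beta(F_N(X))-\tr V_\beta(X)=H(\tau_X).
\end{gather*}
If $\tau$ is a phase and $d(\tau)<\rho$, then $J(\tau)\leq H(\tau)$.
\end{lem}

\begin{proof}
Suppose not. Then there are $\varepsilon>0$ and an open neighbourhood $\cO$ of $\tau$ on which $J-H\geq\varepsilon$ and $d<\rho$. Let $A_N=\{X\in\Omega_N':\tau_X\in\cO\}$. By Definition \ref{def:well}(2), $F_N(A_N)\subseteq\Omega_N$. Changing variables,
\[
1\geq\mu_N(F_N(A_N))=\int_{A_N}e^{N^2(J-H)(\tau_X)}\,\mu_N(dX)\geq e^{\varepsilon N^2}\mu_N(A_N).
\]
Proposition \ref{prop:energy} then gives $\mu_N\{\tau_X\in\cO\}\leq e^{-\varepsilon N^2}+e^{-N^2}$, so $\tau$ is not a phase.
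\end{proof}

\section{Asymptotic analysis of the phases}\label{sec:Asymptotics}

\begin{thm}\label{thm:abstract}
Let $W$ be admissible, let a well of width $\rho$ and depth $\eta$ be given, and let $\beta$ satisfy \eqref{eqn:beta0}. Then every phase $\tau$ belongs to $\Sigma_{R_0}$, satisfies $\tau(W)\leq C_0\beta^{-1/2}$, and is a stable free Gibbs law for $V_\beta$.
\end{thm}

Lemma \ref{lem:change} applies only to maps which respect the cutoff $R$. We first use inward pointing vector fields to show that a phase stays away from the cutoff. General vector fields can be treated after that.

\subsection{Uniform boundedness}

\begin{prop}\label{prop:bounded}
Every phase belongs to $\Sigma_{R_0}$.
\end{prop}

\begin{proof}
Fix $j\geq0$ and take $p_i=-x_i^{2j+1}$. This is the cyclic gradient of $-\sum_ix_i^{2j+2}/(2j+2)$. For small $s>0$, the map $X\mapsto X+sp(X)$ sends $\B_N$ injectively into itself and moves points by less than $\rho$. By \eqref{eqn:Jacobian} and Lemma \ref{lem:change},
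\[
J_{sp}(\tau)\leq\tau^{sp}(V_\beta)-\tau(V_\beta).
\]
Divide by $s$ and let $s\downarrow0$. By \eqref{eqn:derivatives},
\begin{equation}\label{eqn:onesided}
\beta\sum_i\tau\big((Dx_i^{D-1}+h_i)x_i^{2j+1}\big)\leq\sum_i\sum_{l=0}^{2j}\tau(x_i^l)\tau(x_i^{2j-l}).
\end{equation}

Put $m_l=\max_i\tau(|x_i|^l)$, $q=D+2j$ and $a=m_q^{1/q}$. If $a\geq a_0$, H\"older's inequality shows that the left side of \eqref{eqn:onesided} is at least $\beta(Da^q-C_1a^{q-1})\geq m_q$. In all cases, therefore,
\begin{equation}\label{eqn:recursion}
m_q\leq\max\Big(a_0^q,\ n\sum_{l=0}^{2j}m_lm_{2j-l}\Big).
\end{equation}

We claim that $m_l\leq R_0^l/(l+1)^2$ for all even $l$. Note that $a_0^l\leq R_0^l/(l+1)^2$ for even $l$, since $(l+1)^2\leq3^l$. Taking $j=0$ in \eqref{eqn:recursion} gives $m_D\leq a_0^D$, which proves the claim for $l\leq D$.

Now let $q=D+2j>D$, and assume the claim for smaller even indices. For odd $l<2j$, Cauchy--Schwarz gives
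\[
m_l\leq(m_{l-1}m_{l+1})^{1/2}\leq\frac{2R_0^l}{(l+1)^2}.
\]
Also,
\[
\sum_{l=0}^{2j}\frac1{(l+1)^2(2j-l+1)^2}=\frac1{(2j+2)^2}\sum_{l=0}^{2j}\Big(\frac1{l+1}+\frac1{2j-l+1}\Big)^2\leq\frac7{(2j+2)^2}.
\]
Since $q+1\leq D(2j+2)$, we obtain
\[
n\sum_{l=0}^{2j}m_lm_{2j-l}\leq\frac{28nD^2R_0^{q-D}}{(q+1)^2}\leq\frac{R_0^q}{(q+1)^2}.
\]
This proves the claim. Taking $l$th roots gives $\|x_i\|\leq R_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:abstract}}
Choose a smooth function $f:\mathbb R\to(-R,R)$ with $f'>0$ and with $f(t)=t$ for $|t|\leq R_0+1$. Let $f^{[1]}(t,t')$ be its divided difference, a continuous positive function. On Hermitian matrices the map $A\mapsto f(A)$ is injective and $C^1$. Its Jacobian is $\prod_{a,b=1}^Nf^{[1]}(\lambda_a,\lambda_b)$, where the $\lambda_a$ are the eigenvalues of $A$.

Let $p\in L^n$ be selfadjoint. Take $|s|$ so small that \eqref{eqn:Jacobian} and \eqref{eqn:entropychange} hold, and that $\|sp_i\|<\min(1,\rho/\sqrt n)$ under every law in $\Sigma_R$. Define
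\[
F_N(X)_i=f(X_i+sp_i(X)).
\]
This maps $\B_N$ injectively into itself. Its Jacobian is $e^{N^2J(\tau_X)}$, where
\[
J(\sigma)=J_{sp}(\sigma)+\sum_i\iint\log f^{[1]}(t,t')\,\nu_i^\sigma(dt)\,\nu_i^\sigma(dt')
\]
and $\nu_i^\sigma$ is the spectral distribution of $x_i+sp_i$ under $\sigma$. The function $J$ is continuous on $\Sigma_R$. The functions $H$ and $d$ of Lemma \ref{lem:change} are defined on $\Sigma_R$ by functional calculus, and they are continuous by polynomial approximation of $f$.

Let $\tau$ be a phase. By Proposition \ref{prop:bounded}, $f$ is the identity on the spectrum of $x_i+sp_i$, and $f^{[1]}=1$ there. Hence $J(\tau)=J_{sp}(\tau)$ and $d(\tau)<\rho$. Lemma \ref{lem:change} gives
\begin{equation}\label{eqn:twosided}
J_{sp}(\tau)\leq\tau^{sp}(V_\beta)-\tau(V_\beta),
\end{equation}
now for small $s$ of either sign. Together with \eqref{eqn:entropychange} and Proposition \ref{prop:energy}, this shows that $\tau$ is stable.

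Both sides of \eqref{eqn:twosided} vanish at $s=0$, so their derivatives there agree. Take $p$ with only one nonzero component. By \eqref{eqn:derivatives} we obtain \eqref{eqn:SD} for selfadjoint test polynomials, and then for all polynomials by linearity. The bound on $\tau(W)$ is part of Proposition \ref{prop:energy}. \qed

\section{Wells from property (T)}\label{sec:Kazhdan}

\subsection{The potential}
Let $\Gamma$ be as in Theorem \ref{thm:main}, with generators $a_1,\dots,a_n$. Let $k\geq2$ be a common multiple of their orders. There is a finite presentation
\[
\Gamma=\langle a_1,\dots,a_n\mid a_1^k,\dots,a_n^k,\ w_1,\dots,w_l\rangle.
\]
Replacing $a_i^{-1}$ by $a_i^{k-1}$, we may assume that no inverses occur in the words $w_j$. Let $W$ be an admissible polynomial with relations
\[
g_j=w_j(\omega(x_1),\dots,\omega(x_n))-1.
\]
The zeros $Y$ of $W$ in a tracial von Neumann algebra then correspond bijectively to the homomorphisms $\pi$ from $\Gamma$ to its unitary group, by $\pi(a_i)=\omega(Y_i)$. We write $Y=Y^\pi$.

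Let $\kappa$ be a Kazhdan constant and put $r=\kappa/3$. For a representation $\pi:\Gamma\to U(N)$ and $X\in\B_N$, set
\[
d_\pi(X)=\min_{u\in U(N)}\|X-uY^\pi u^*\|_2.
\]

\subsection{The energy barrier}

\begin{lem}\label{lem:commutant}
Let $\pi_j:\Gamma\to U(N_j)$ be irreducible representations. Let $\M$ be the ultraproduct of the algebras of $N_j\times N_j$ matrices, and let $\pi$ be the induced homomorphism into its unitary group. Then $\pi(\Gamma)'\cap\M=\C$.
\end{lem}

\begin{proof}
By Schur's lemma, conjugation by $\pi_j$ has no nonzero invariant vector in the space of traceless matrices. By \eqref{eqn:Kazhdan},
\[
\kappa\|A-\tr A\|_2\leq\max_i\|[\pi_j(a_i),A]\|_2
\]
for every matrix $A$. This inequality passes to $\M$.
\end{proof}

\begin{prop}\label{prop:barrier}
There is $\eta>0$ such that, for every $N$, every irreducible $\pi:\Gamma\to U(N)$ and every $X\in\B_N$,
\[
r/2\leq d_\pi(X)\leq r\quad\Longrightarrow\quad\tr W(X)\geq\eta.
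\]
\end{prop}

\begin{proof}
Otherwise there are irreducible representations $\pi_j$ and tuples $X^{(j)}\in\B_{N_j}$ with $r/2\leq d_{\pi_j}(X^{(j)})\leq r$ and $\tr W(X^{(j)})\to0$. After conjugating, we may assume that $\|X^{(j)}-Y^{\pi_j}\|_2\leq r$.

Form $\M$ and $\pi$ as in Lemma \ref{lem:commutant}. The sequence $X^{(j)}$ defines a zero of $W$ in $\M$. This zero is $Y^{\pi'}$ for a homomorphism $\pi'$, and $\|Y^{\pi'}-Y^\pi\|_2\leq r$. Let $\Gamma$ act on $L^2(\M)$ by
\[
g\cdot\xi=\pi'(g)\,\xi\,\pi(g)^*.
\]
Apply \eqref{eqn:Lipschitz} to left multiplication by $Y_i^{\pi'}$ and right multiplication by $Y_i^\pi$. It shows that each generator moves the unit vector $1$ by at most $2r<\kappa$. Hence there is a nonzero invariant vector.

The partial isometry $v\in\M$ in the polar decomposition of this vector satisfies $\pi'(g)v=v\pi(g)$ for all $g$. Thus $v^*v$ is a nonzero projection commuting with $\pi(\Gamma)$. By Lemma \ref{lem:commutant}, $v^*v=1$. As $\M$ is finite, $v$ is unitary, and $Y^{\pi'}=vY^\pi v^*$. Lifting $v$ to unitary matrices shows that $d_{\pi_j}(X^{(j)})\to0$ along the ultrafilter. This is a contradiction.
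\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Take $\eta$ from Proposition \ref{prop:barrier}, put $\rho=r/2$, and define $\beta_0$ by \eqref{eqn:beta0}. These constants do not depend on a choice of representations. Let $\beta\geq\beta_0$.

Let $\varphi$ be a limit character. Choose irreducible representations $\pi_N:\Gamma\to U(N)$, for $N$ in an infinite set, with $\tr\pi_N\to\varphi$. The sets
\[
\Omega_N'=\{X\in\B_N:d_{\pi_N}(X)\leq r/2\},\qquad\Omega_N=\{X\in\B_N:d_{\pi_N}(X)\leq r\}
\]
form a well of width $\rho$ and depth $\eta$. Let $\tau$ be a phase. Theorem \ref{thm:abstract} gives assertions (1) and (2).

Since $\mu_N(\Omega_N')\to1$, there are $N_j\to\infty$ and $X^{(j)}\in\Omega_{N_j}'$ whose laws converge to $\tau$. After conjugating, we have $\|X^{(j)}-Y^{\pi_{N_j}}\|_2\leq r/2$. In the ultraproduct $\M$ we obtain a tuple $X$ with law $\tau$ and a homomorphism $\pi$ with character $\varphi$, such that
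\[
\|X-Y^\pi\|_2\leq r/2.
\]
Put $M=W^*(X)\cong M_\tau$ and $Q=\pi(\Gamma)''\cong L_\varphi(\Gamma)$. By (B) of Section \ref{subsec:T}, $M$ is a $\mathrm{II}_1$ factor. By Lemma \ref{lem:commutant}, $Q$ has trivial relative commutant in the $\mathrm{II}_1$ factor $\M$. Hence $Q$ is also a $\mathrm{II}_1$ factor.

Let $e$ be the orthogonal projection of $L^2(\M)$ onto $L^2(M)$, and let $\M_1=\langle\M,e\rangle$ be the basic construction. It is a semifinite factor with $e\M_1e\cong M$. We normalize its trace $\Tr$ so that $\Tr e=1$. If $E_M$ is the conditional expectation onto $M$, then
\[
\|[Y_i^\pi,e]\|_{2,\Tr}^2=2\|Y_i^\pi-E_M(Y_i^\pi)\|_2^2\leq2\|Y_i^\pi-X_i\|_2^2\leq r^2/2.
\]
Let $\Gamma$ act on $L^2(\M_1,\Tr)$ by conjugation through $\pi$. By \eqref{eqn:Lipschitz}, each generator moves the unit vector $e$ by at most $\sqrt2\,r<\kappa$. There is therefore an invariant vector $\xi\neq0$.

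For small $\varepsilon>0$, the spectral projection $f=\mathbf 1_{(\varepsilon,\infty)}(|\xi|)$ commutes with $Q$ and has trace $t\in(0,\infty)$. The map $y\mapsto yf$ is a normal unital homomorphism from $Q$ into $f\M_1f\cong M^t$. It is injective because $Q$ is a factor. This proves (3). The last assertion of the theorem follows from (A). \qed

\section{Consequences}\label{sec:Consequences}

\subsection{A continuum of factors: Proof of Corollary \ref{cor:continuum}}
We need a group with two torsion generators and many limit characters. The use of a central extension follows \cite{NPS}, and the reduction to two generators is the wreath product device of \cite{NN}.

\subsubsection{The group}
Let $G\subset\SL_5(\Z)$ be the group of integer matrices
\[
\begin{pmatrix}1&u&z\\0&A&v\\0&0&1\end{pmatrix},\qquad A\in\SL_3(\Z).
\]
It is an extension of $\SL_3(\Z)$ by a discrete Heisenberg group, so it is finitely presented. Let $Z\cong\Z$ be the central subgroup given by $A=1$, $u=0$, $v=0$.

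The subgroups $\{v=0,z=0\}$ and $\{u=0,z=0\}$ are both isomorphic to $\Z^3\rtimes\SL_3(\Z)$. Each element of $Z$ is a single commutator of elements of these subgroups. Hence each element of $G$ is a product of at most six of their elements. By property (T), a sufficiently almost invariant unit vector is moved by less than $1/12$ by every element of either subgroup, and thus by at most $1/2$ by every element of $G$. The vector of least norm in the closed convex hull of its orbit is then nonzero and invariant. So $G$ has property (T).

The group $\SL_3(\Z)$ is perfect and generated by involutions, and its normal closure in $G$ is all of $G$. Hence $G$ is perfect and is generated by finitely many involutions $t_1,\dots,t_m$. Put $h=2^{m+2}$ and
\[
\Gamma=G^h\rtimes\Z/h\Z,
\]
where $\Z/h\Z$ shifts the coordinates. This group is finitely presented and has property (T).

Let $a_1$ be the shift. Let $a_2\in G^h$ have $t_i$ in position $2^i$ for $1\leq i\leq m$, and the identity elsewhere. Both have finite order. Let $b_i$ be the shift of $a_2$ which has $t_i$ in position $0$. For $i\neq j$, uniqueness of binary expansions shows that the supports of $b_i$ and $b_j$ meet only at $0$. So $[b_i,b_j]$ is $[t_i,t_j]$ placed in position $0$. Conjugating by words in the $b_i$ produces all of $[G,G]=G$ in that position. Thus $a_1$ and $a_2$ generate $\Gamma$. If $n>2$, we add generators equal to the identity.

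\subsubsection{The characters}
For $\theta\in[0,2\pi)$ define
\[
\varphi_\theta(g)=\begin{cases}e^{\mathrm i\theta(z_1+\dots+z_h)}&\text{if }g=(z_1,\dots,z_h)\in Z^h,\\0&\text{if }g\notin Z^h.\end{cases}
\]
This extends a conjugation invariant character of the normal subgroup $Z^h$ by zero, so it is a positive definite class function. The algebra $Q_\theta=L_{\varphi_\theta}(\Gamma)$ is a twisted group von Neumann algebra of
\[
\Gamma/Z^h=\big((\Z^3\oplus\Z^3)\rtimes\SL_3(\Z)\big)^h\rtimes\Z/h\Z.
\]
All nontrivial conjugacy classes of this quotient are infinite. The Fourier coefficients of a central element of $Q_\theta$ are square summable, and their moduli are constant on conjugacy classes. So $Q_\theta$ is a factor, and $\varphi_\theta$ is extreme among normalized positive definite class functions.

Now reduce matrix entries modulo an integer $l$. The same formula, with $\theta$ replaced by the nearest element of $(2\pi/l)\Z$, defines a normalized positive definite class function on the resulting finite quotient of $\Gamma$. As $l\to\infty$, these functions converge pointwise to $\varphi_\theta$. Thus $\varphi_\theta$ lies in the closed convex hull of the normalized finite dimensional irreducible characters. By Milman's converse to the Krein--Milman theorem, it is a limit of such characters. Their dimensions tend to infinity, since otherwise compactness would make $Q_\theta$ finite dimensional. Hence $\varphi_\theta$ is a limit character.

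Let $\tau_\theta$ be given by Theorem \ref{thm:main}, so that $Q_\theta\subseteq(M_{\tau_\theta})^t$ for some $t>0$. On the copy of $\SL_3(\Z)\times\SL_3(\Z)$ in two coordinates of $G^h$, the function $\varphi_\theta$ is the regular character. Therefore $M_{\tau_\theta}$ contains
\[
L(\SL_3(\Z))^{1/t}\,\overline\otimes\,L(\SL_3(\Z)).
\]
This proves (1).

\subsubsection{Separability}
For (2) we use the separability argument of Connes, in the form developed in \cite{Ozawa,NPS}. Let $\widetilde P=P\,\overline\otimes\,B(\ell^2)$ and let $z=(1,0,\dots,0)\in Z^h$. If $M_{\tau_\theta}$ embeds in an amplification of $P$, then so does $Q_\theta$. We obtain a nonzero finite projection $f_\theta\in\widetilde P$ and a homomorphism $\pi_\theta$ from $\Gamma$ to the unitary group of $f_\theta\widetilde Pf_\theta$, with $\pi_\theta(z)=e^{\mathrm i\theta}f_\theta$.

Suppose this happens for uncountably many parameters. Since $L^2(\widetilde P)$ is separable, there are such parameters $\theta$ and $\theta_j\neq\theta$ with
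\[
f_{\theta_j}\to f_\theta,\qquad\pi_{\theta_j}(a_i)\to\pi_\theta(a_i)\qquad\text{in }L^2(\widetilde P).
\]
Let $\Gamma$ act on $f_{\theta_j}L^2(\widetilde P)f_\theta$ by $g\cdot\xi=\pi_{\theta_j}(g)\xi\pi_\theta(g)^*$, and put $\xi_j=f_{\theta_j}f_\theta$. Both $\xi_j$ and $a_i\cdot\xi_j$ tend to $f_\theta\neq0$. By \eqref{eqn:Kazhdan}, this representation has a nonzero invariant vector when $j$ is large. But $z$ acts in it as the scalar $e^{\mathrm i(\theta_j-\theta)}\neq1$, a contradiction. \qed

\subsection{Solutions with no matrix model: Proof of Theorem \ref{thm:phantom}}

\subsubsection{Games}
Consider a two-player game with questions $j\in\{0,\dots,m-1\}$ and answers $a\in\{1,\dots,l\}$, where $m\geq2$. It is specified by a probability distribution on pairs of questions and a set of winning quadruples $(j,a,j',a')$. A \emph{matrix strategy} is a family of projections $A_{j,a}$ in a matrix algebra with $\sum_aA_{j,a}=1$ for each $j$. It answers $(a,a')$ to $(j,j')$ with probability $\tr(A_{j,a}A_{j',a'})$. Call a quadruple \emph{forbidden} if it loses and its pair of questions has positive probability. A strategy wins with probability one exactly when $A_{j,a}A_{j',a'}=0$ for every forbidden quadruple.

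We use the theorem of Ji, Natarajan, Vidick, Wright and Yuen \cite{JNVWY} in its synchronous form, for which see also \cite{GH}. \emph{There is an algorithm which associates a game to each Turing machine $T$. If $T$ halts, some matrix strategy wins with probability one. If $T$ does not halt, every matrix strategy wins with probability at most $1/2$.}

\subsubsection{Encoding by two matrices}
Given such a game, let $k=ml$ and identify $\{1,\dots,k\}$ with the set of pairs $(j,a)$. Let $E_{j,a}$ be the Lagrange polynomial in $x_1$ which interpolates the indicator of $(j,a)$. Put
\[
P_j=\sum_aE_{j,a},\qquad u=\omega(x_2),\qquad\widetilde A_{j,a}=(u^*)^jE_{j,a}u^j.
\]
Let $W_T$ be the admissible polynomial, with $K$ minimal, whose relations are
\[
uP_ju^*-P_{j+1}\quad(j\bmod m),\qquad\widetilde A_{j,a}\widetilde A_{j',a'}\quad((j,a,j',a')\text{ forbidden}).
\]
Its coefficients are algebraic numbers. The polynomial $W_T$ and the associated integers $R_0$ and $C_0$ can be computed from $T$.

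Suppose $T$ halts, and take a perfect strategy on $\C^N$. On $\C^m\otimes\C^N$, let $E_{j,a}$ be $A_{j,a}$ placed in the $j$th block, and let $u$ be the cyclic shift of the blocks. Set any remaining variables equal to $1$. This defines a matrix zero of $W_T$.

Suppose $T$ does not halt. We claim that
\begin{equation}\label{eqn:gap}
\inf_{N,X}\tr W_T(X)>0,
\end{equation}
where $X$ ranges over all Hermitian tuples. Assume instead that $\tr W_T(X)\to0$ along a sequence. Round each eigenvalue of $X_i$ to the nearest point of $\{1,\dots,k\}$, obtaining $X_i'$. Since $\operatorname{dist}(t,\{1,\dots,k\})^k\leq|c(t)|$, we have $\tr|X_i-X_i'|^D\to0$. By H\"older's inequality, $\tr W_T(X')\to0$ as well.

The bounded sequence $X'$ thus defines a zero of $W_T$ in a matrix ultraproduct $\M$. There $P_0$ has trace $1/m$, and $P_0\M P_0$ is again a matrix ultraproduct. For each $j$, the $\widetilde A_{j,a}$ form a partition of unity in this corner, and all forbidden products vanish. Lifting these partitions gives matrix strategies whose winning probabilities tend to one along the ultrafilter. This contradiction proves \eqref{eqn:gap}.

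\subsubsection{The computability argument}
We finish by adapting the argument with which \cite{JNVWY,GH} deduce the failure of Connes embedding. Let $\mathcal K(T,\beta)$ be the set of laws $\tau\in\Sigma_{R_0}$ which solve \eqref{eqn:SD} for $\frac12\sum_ix_i^2+\beta W_T$ and satisfy $\beta\,\tau(W_T)^2\leq C_0^2$.

If $T$ halts, then $W_T$ has matrix zeros in infinitely many dimensions. In those dimensions, $\Omega_N'=\Omega_N=\B_N$ is a well of width $\sqrt n$ and infinite depth, and \eqref{eqn:beta0} gives $\beta_0=1$. By Theorem \ref{thm:abstract}, $\mathcal K(T,\beta)$ is nonempty for every $\beta\geq1$. Hence the set
\[
\mathcal S=\{T:\mathcal K(T,\beta)=\emptyset\text{ for some rational }\beta\geq1\}
\]
contains only machines which do not halt.

The set $\mathcal S$ is recursively enumerable. To see this, regard a law as the list of its moments, which is a point of the compact product of discs $|\tau(p)|\leq R_0^{\deg p}$. For rational $\beta$, membership in $\mathcal K(T,\beta)$ is expressed by a computable list of polynomial equations and weak inequalities with algebraic coefficients. These encode normalization, selfadjointness, traciality, positivity of the finite moment matrices, equation \eqref{eqn:SD} on monomials, and the energy bound. By compactness, $\mathcal K(T,\beta)$ is empty exactly when some finite part of the list has no solution in the discs. For each finite part, this is decidable by Tarski's theorem on the theory of real closed fields.

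The set of machines which do not halt is not recursively enumerable. So some such machine $T$ lies outside $\mathcal S$. Take $W=W_T$. Assertion (1) is \eqref{eqn:gap}. Assertion (2) holds for rational $\beta\geq1$ because $T\notin\mathcal S$, and then for real $\beta\geq1$ by compactness of $\Sigma_{R_0}$. Finally, if $M_\tau$ is Connes embeddable, then $\tau$ is a limit of laws of matrix tuples, and so $\tau(W)\geq\eta$. This is incompatible with (2) when $\beta>C_0^2/\eta^2$. \qed

\end{document}
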